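\documentclass[12pt,preprint]{elsarticle}

\usepackage{amsmath,amssymb,url}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\hyp}{{}_2F_1}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newproof{proof}{Proof}

\begin{document}

\begin{frontmatter}

\title{On sets avoiding one distance, the double cap conjecture and the chromatic number of space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Witsenhausen asked how large a measurable subset of the sphere $\Sph^{n-1}$ can be if it contains no two orthogonal
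vectors. Kalai's double cap conjecture predicts that two opposite caps of radius $\pi/4$ are optimal.

This paper proves the conjecture up to a factor $4+o(1)$, so that the answer is of order $2^{-n/2}/\sqrt n$. A single cap
is shown to be optimal up to the same factor for every fixed obtuse forbidden angle. The proof adds constraints to
Schrijver's $\theta$-function: the correlation function of a set avoiding one distance vanishes at that distance together
with about $n/2$ derivatives. The resulting program is bounded by moving its feasible points to a sphere of twice the
dimension.

Finally, the same constraints show that a subset of $\RR^n$ avoiding distance one has density at most $15\cdot2^{-n}$, and
that the chromatic number of $\RR^n$ is at least $2^n/15$, with no measurability assumption on the coloring.
\end{abstract}

\begin{keyword}
Distance-avoiding sets \sep double cap conjecture \sep chromatic number of space \sep Schrijver's $\theta$-function
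\end{keyword}

\end{frontmatter}

\section{Introduction}

Let $\Sph^{n-1}$ be the unit sphere in $\RR^n$, with the uniform probability measure $\sigma$. Packing problems ask for
large subsets of the sphere, or of $\RR^n$, in which all small distances are absent. This paper is about sets in which
just one distance is absent.

There are two obvious ways to build such a set. One is to make it too small to contain the distance: an open cap of
angular radius $\varphi/2$ has no two points at angle $\varphi$. We write $\omega_n(\psi)$ for the measure of a cap of
radius $\psi$. The other is to use several small pieces that are far apart. Two opposite open caps of radius $\pi/4$
contain no orthogonal pair and have measure $2\omega_n(\pi/4)$. Similarly, open balls of diameter one with centers at
least two apart contain no pair at distance one, and their density is at most $2^{-n}$.

The following quantities measure how far these examples can be improved.

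\begin{definition}\label{def:main}
For $0<\varphi<\pi$ let $m(n,\varphi)$ be the supremum of $\sigma(A)$ over measurable $A\subset\Sph^{n-1}$ with no two
points at angle $\varphi$. Let $m_1(\RR^n)$ be the supremum of the upper density
$\limsup_{T\to\infty}|A\cap[-T,T]^n|/(2T)^n$ over measurable $A\subset\RR^n$ with no two points at distance one. For
$X\subset\RR^n$ let $\chi(X)$ be the least number of colors in an arbitrary coloring of $X$ in which points at distance
one get different colors.
\end{definition}

The first two are independence ratios of infinite graphs. We prove upper bounds on them, and lower bounds on
$\chi(\RR^n)$, with the regime $n\to\infty$ in mind.

\subsection{More on distance-avoiding sets}

We recall the conjectures attached to Definition~\ref{def:main} and then a related method.

First, the problem of finding $m(n,\pi/2)$ is due to Witsenhausen~\cite{Wit}. The \textit{double cap conjecture} of
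Kalai~\cite{Kal} states that $m(n,\pi/2)=2\omega_n(\pi/4)$. Kalai also pointed out that it would strengthen the
counterexamples to Borsuk's conjecture.

Second, Erd\H{o}s conjectured that $m_1(\RR^2)<1/4$, which was proved in~\cite{ACMVZ}. The extension
$m_1(\RR^n)<2^{-n}$, $n\ge2$, is attributed to Moser, Larman and Rogers, cf.~\cite{LR,KMOR}. It is known for sets made of
well-separated blocks of small diameter~\cite{KMOR}.

Third, finding $\chi(\RR^n)$ is the Hadwiger--Nelson problem. A coloring with measurable classes needs at least
$1/m_1(\RR^n)$ colors, but this simple argument says nothing about arbitrary colorings.

Finally, our approach resembles an idea that Polyanskiy~\cite{Pol} used for maps between Hamming spaces. He observed that a
graph homomorphism transports not only independent sets but every matrix feasible for Schrijver's $\theta$-function. One can
therefore move such a matrix to a second graph and test it with a certificate that is available there. We likewise
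move the feasible point rather than the set, in two situations where there is no map between vertices. In
Proposition~\ref{pr:double} a differential operator moves it from $\Sph^{n-1}$ to $\Sph^{2n-1}$ and halves the angle. In
Proposition~\ref{pr:rational} it is moved from the rational points of $\RR^n$ to a measurable set. The constraints that
make this useful come from Lemma~\ref{lem:flat}, which has no counterpart in~\cite{Pol}.

\section{Main results}

Witsenhausen~\cite{Wit} showed that $m(n,\pi/2)\le1/n$. Exponential bounds were obtained by the polynomial method of Frankl
and Wilson~\cite{FW} and improved by Raigorodskii~\cite{Rai99}. They have the form $(c+o(1))^{-n}$ with $c<1.23$, whereas
the conjecture predicts $c=\sqrt2$. Indeed, for fixed $\psi<\pi/2$,
\begin{equation}\label{eq:cap}
 \omega_n(\psi)=(1+o(1))\frac{\sin^{n-1}\psi}{\sqrt{2\pi n}\,\cos\psi}\,.
\end{equation}
In Euclidean space the strongest asymptotic bounds known to us are
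$$ m_1(\RR^n)\le(1.268+o(1))^{-n},\qquad (1.239+o(1))^n\le\chi(\RR^n)\le(3+o(1))^n\,, $$
due respectively to Bachoc, Passuello and Thiery~\cite{BPT}, Raigorodskii~\cite{Rai00}, and Larman and Rogers~\cite{LR}.

The $\theta$-function was brought to these problems in~\cite{BNOV,OV}. On the sphere it works as follows. For a measurable
set $A$, let $K_A(t)$ be the probability that a uniformly random pair with inner product $t$ lies in $A\times A$. Then
\begin{equation}\label{eq:kernel}
 K_A(t)=\sum_{k\ge0}c_kG_k(t),\qquad c_k\ge0,\quad c_0=\sigma(A)^2,\quad\sum_kc_k=\sigma(A)\,,
\end{equation}
where $G_k$ are the Gegenbauer polynomials with $G_k(1)=1$. Consequently, $m(n,\varphi)$ is at most
\begin{equation}\label{eq:theta}
 \theta_S(n,\varphi)=\sup\left\{\frac{c_0}{\sum_kc_k}:\ c_k\ge0,\ K=\sum_kc_kG_k\ge0,\ K(\cos\varphi)=0\right\}.
\end{equation}
For $\varphi=\pi/2$ the kernel $K(t)=t^2$ is feasible and has value $1/n$, so~\eqref{eq:theta} gives nothing beyond
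Witsenhausen's bound. Stronger relaxations give the best bounds in small dimensions, see~\cite{DP,DOV,Bek}.

We will see that $t^2$ is very far from any kernel $K_A$. If $A$ avoids the angle $\varphi$, then $K_A$ must have a zero of
order about $n/2$ at $\cos\varphi$. With this constraint added, \eqref{eq:theta} becomes tight up to a constant factor for
$\varphi\ge\pi/2$.

\begin{theorem}\label{th:sphere}
For even $n\ge4$ and $0<\varphi<\pi$,
\begin{equation}\label{eq:sphere}
 m(n,\varphi)\le\gamma_n\,\frac{\sin^n(\varphi/2)+\cos^n(\varphi/2)}{\sin(\varphi/2)\cos(\varphi/2)}\,,\qquad
 \gamma_n=\frac{2\,\Gamma(n-2)}{\sqrt\pi\,\Gamma(n-3/2)}\,.
\end{equation}
Consequently, as $n\to\infty$ through all integers,
\begin{align}
 1\le\frac{m(n,\pi/2)}{2\omega_n(\pi/4)}&\le4+o(1)\,,\label{eq:dcap}\\
 1\le\frac{m(n,\varphi)}{\omega_n(\varphi/2)}&\le4+o(1)\qquad\text{for fixed }\varphi\in(\pi/2,\pi)\,.\label{eq:obtuse}
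\end{align}
Along even $n$ the constant $4$ can be replaced by $2\sqrt2$.
\end{theorem}

\begin{remark}
By~\eqref{eq:cap} and~\eqref{eq:dcap}, $m(n,\pi/2)=\Theta(2^{-n/2}/\sqrt n)$. This determines the order of magnitude in
Witsenhausen's problem. We do not prove the exact equality conjectured by Kalai.
\end{remark}

The same constraints apply in Euclidean space, where they give the conjectured bound $2^{-n}$ up to a constant factor.

\begin{theorem}\label{th:euclid}
For all $n\ge1$ we have $m_1(\RR^n)\le15\cdot2^{-n}$.
\end{theorem}

The proof of Theorem~\ref{th:euclid} differentiates a function built from the set, so measurability might seem essential.
Nevertheless, the consequence for colorings holds without it, and already for the rational points.

\begin{theorem}\label{th:chi}
For all $n\ge1$ we have $\chi(\RR^n)\ge\chi(\QQ^n)\ge2^n/15$.
\end{theorem}

Theorem~\ref{th:sphere} also gives the consequence for Borsuk's problem that Kalai anticipated. Let $b(d)$ be the least
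number such that every bounded subset of $\RR^d$ of positive diameter can be divided into $b(d)$ parts of smaller diameter.

\begin{corollary}\label{cor:borsuk}
There is a constant $c>0$ such that $b(d)\ge c\,d^{1/4}2^{\sqrt{d/2}}$ for all $d\ge1$.
\end{corollary}

Here $2^{1/\sqrt2}=1.632\ldots$, to be compared with the bases $1.2$ of Kahn and Kalai~\cite{KK} and $1.2255$ of
Raigorodskii~\cite{Rai99}.

\medskip
Section~\ref{sec:flat} establishes the new constraints and the two ways of moving a feasible point.
Section~\ref{sec:proofs} derives Theorems~\ref{th:sphere}--\ref{th:chi} and Corollary~\ref{cor:borsuk} from them.
Section~\ref{sec:disc} contains numerical values and open problems.

\section{Flat kernels}\label{sec:flat}

We begin with notation. On $\Sph^{n-1}$ put
$$ G_k(t)=G_k^{(n)}(t)=\hyp\left(-k,k+n-2;\tfrac{n-1}2;\tfrac{1-t}2\right),\qquad\lambda_k=k(k+n-2)\,, $$
so that
\begin{equation}\label{eq:ode}
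 (1-t^2)G_k''-(n-1)tG_k'+\lambda_kG_k=0\,.
\end{equation}
For $f\in L^2(\Sph^{n-1})$ let $f_k$ be its component among the spherical harmonics of degree $k$; then
$-\Delta f_k=\lambda_kf_k$. Let $R_tf(x)$ be the mean of $f$ over $\{y:\langle x,y\rangle=t\}$, and let $\varpi$ be the law
of $\langle x,y\rangle$ for independent uniform $x,y$.

In Euclidean space we work on a torus $\TT=\RR^n/T\ZZ^n$ with its uniform probability measure and characters
$e_k(x)=\exp(2\pi i\langle k,x\rangle/T)$, $k\in\ZZ^n$. The mean of $e_k$ over the unit sphere is
$$ \hat\sigma(k)=\Omega_n(r_k),\qquad r_k=2\pi|k|/T,\qquad\Omega_n(r)=\Gamma(n/2)(2/r)^{n/2-1}J_{n/2-1}(r)\,. $$
For measurable $g:\TT\to[0,1]$ define
\begin{equation}\label{eq:Q}
 \cQ(g)=\int_\TT\int_{\Sph^{n-1}}g(x)g(x+y)\,d\sigma(y)\,dx=\sum_k|\hat g(k)|^2\hat\sigma(k)\,.
\end{equation}
On either space, $H^j$ is the Sobolev space of functions with $j$ weak derivatives in $L^2$. Equivalently, the
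coefficients of the function remain square-summable after multiplication by the $j$-th power of the frequency. A
measurable set contains a Borel set of the same measure, so we take all measurable sets to be Borel.

We use the following standard facts.
\begin{itemize}
\item (Funk--Hecke) $R_tf=\sum_kG_k(t)f_k$. With $f=1_A$ we have $K_A(t)=\langle f,R_tf\rangle$, which
is~\eqref{eq:kernel} with $c_k=\|f_k\|^2$.
\item (Decay) For fixed $n$ and $j$, uniformly for $t$ in compact subsets of $(-1,1)$,
\begin{equation}\label{eq:decay}
 \frac{d^j}{dt^j}G_k(t)=O\big((1+k)^{j+1-n/2}\big),
\end{equation}
see~\cite[(4.21.7) and Theorem 8.21.8]{Sze}. Also $\Omega_n(r)=O((1+r)^{-(n-1)/2})$.
\item (Locality) If $u\in H^1$, then $\nabla u=0$ almost everywhere on $\{u=0\}$, see~\cite[Lemma 7.7]{GT}. Applying this
repeatedly in coordinate charts gives
\begin{equation}\label{eq:local}
 u\in H^j,\ u=0\text{ a.e.\ on }A\quad\Longrightarrow\quad\Delta^iu=0\text{ a.e.\ on }A\quad(2i\le j)\,.
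\end{equation}
\item (Restriction) Averaging over all great subspheres, respectively all parallel hyperplanes, bounds the density of a set
by the largest density of a section. In particular,
\begin{equation}\label{eq:mono}
 m(n,\varphi)\le m(n-1,\varphi)\,.
\end{equation}
\end{itemize}

For even $n\ge4$ put $h=n/2-1$. By~\eqref{eq:decay}, a series $K=\sum_kc_kG_k$ with $\sum_k|c_k|<\infty$ is $h$ times
continuously differentiable on $(-1,1)$ and may be differentiated termwise up to that order. We call $K$ \textit{flat at}
$t_0$ if $K^{(j)}(t_0)=0$ for $0\le j\le h$. The main lemma of this section is the following.

\begin{lemma}\label{lem:flat}
\textup{(a)} Let $n\ge4$ be even. If a measurable set $A\subset\Sph^{n-1}$ has no two points at angle $\varphi\in(0,\pi)$,
then $K_A$ is flat at $\cos\varphi$.

\textup{(b)} Let $n\ge3$ be odd. If $E\subset\TT$ is measurable and $\cQ(1_E)=0$, then for every even polynomial $P$ of
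degree at most $(n-1)/2$,
\begin{equation}\label{eq:flatE}
 \sum_k|\hat 1_E(k)|^2\,\Omega_n(r_k)P(r_k)=0\,.
\end{equation}
\end{lemma}

The proof is postponed to the end of the section. Density points have been used in measurable coloring problems since
Falconer~\cite{Fal}, and the decay of $\hat\sigma$ has been used for distance problems since Bourgain~\cite{Bou}. The lemma
combines the two, with~\eqref{eq:local} in the role of the density theorem.

We now describe how a kernel is moved to a sphere of higher dimension. Let $n\ge4$ be even and $a=(n-1)/2$. For a function
$I$ on $(0,1)$ and $0<\psi<\pi/2$ define
$$ (DI)(\psi)=(-1)^h\sin^{n-1}\psi\;\frac{d^h}{ds^h}\big(s^{-a}I(s)\big)\Big|_{s=\sin^2\psi}\,. $$
Note that $s=\sin^2\psi$ corresponds to the inner product $1-2s=\cos2\psi$.

\begin{proposition}\label{pr:double}
Let $I_k(s)=\int_{1-2s}^1G_k\,d\varpi$. Then $DI_k=b_kU_k$, where
\begin{equation}\label{eq:bk}
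 b_k=\frac{\Gamma(n-1)}{\Gamma(a)}\cdot\frac{\Gamma(k+n-3/2)}{\Gamma(n-1/2)\,\Gamma(k+1/2)}>0\,,
\end{equation}
the function $U_0$ is increasing, and for $k\ge1$
\begin{align}
 U_k(\psi)&=\sin^{n-1}\psi\,\cos\psi\;\hyp\big(1-k,k+n-1;n-\tfrac12;\sin^2\psi\big)\label{eq:U1}\\
 &=\sin^{n-1}\psi\;G^{(2n)}_{2k-1}(\cos\psi)\,.\label{eq:U2}
\end{align}
\end{proposition}

\begin{proof}
If $t$ has law $\varpi$, then $(1-t)/2$ has density $(s(1-s))^{a-1}/\mathrm B(a,a)$. Put $p=a+k$. Euler's transformation
gives
$$ (1-s)^{a-1}G_k(1-2s)=\hyp(p,1-p;a;s)\,. $$
Multiplying by $s^{a-1}$ and integrating the power series, we get
$$ s^{-a}I_k(s)=\frac{\hyp(p,1-p;a+1;s)}{a\,\mathrm B(a,a)}\,. $$
Differentiating $h$ times raises all three parameters by $h$ and produces the factor $(p)_h(1-p)_h/(a+1)_h$, where
$(x)_h=\Gamma(x+h)/\Gamma(x)$ is the rising factorial. Since $h=a-1/2$,
$$ (p)_h(1-p)_h=(-1)^h\frac{\Gamma(k+n-3/2)}{\Gamma(k+1/2)}\,,\qquad
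 a\,\mathrm B(a,a)(a+1)_h=\frac{\Gamma(a)\Gamma(n-1/2)}{\Gamma(n-1)}\,. $$
Hence $DI_k=b_kU_k$ with
$$ U_k(\psi)=\sin^{n-1}\psi\;\hyp\big(k+n-\tfrac32,\tfrac12-k;n-\tfrac12;\sin^2\psi\big)\,. $$
For $k=0$ this is a series in $\sin\psi$ with nonnegative coefficients, so it is increasing. For $k\ge1$ Euler's
transformation gives~\eqref{eq:U1}. Finally, \eqref{eq:U2} is the expression of an odd Gegenbauer polynomial through a Jacobi
polynomial~\cite[(4.1.5)]{Sze}.
\qed
\end{proof}

The second proposition removes the measurability assumption. For a positive integer $q$ let
$S_q=\Sph^{n-1}\cap q^{-1}\ZZ^n$, and let $\hat\sigma_q(k)$ be the mean of $e_k$ over $S_q$. We quote two results on the
integer points of the sphere of radius $q$, rescaled to our notation. Both hold for fixed $n\ge5$ and $T$.
\begin{itemize}
\item (Equidistribution~\cite{Pom}) For each $k$ we have $\hat\sigma_q(k)\to\hat\sigma(k)$ as $q\to\infty$.
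\item (Magyar~\cite{Mag}; see also~\cite{MSW} and~\cite[Proposition 1]{LM}) For every $\eta>0$ there are an integer
$Q\ge2$ and a number $R$ such that, for all sufficiently large $q$ and all $k\in\ZZ^n$,
\begin{equation}\label{eq:magyar}
 \dist\big(k,(qT/Q)\ZZ^n\big)>R\quad\Longrightarrow\quad|\hat\sigma_q(k)|\le\eta\,.
\end{equation}
\end{itemize}

\begin{proposition}\label{pr:rational}
Let $n\ge5$, let $T$ be a positive integer, and put $\TT_q=(q^{-1}\ZZ/T\ZZ)^n\subset\TT$. Suppose that for every $q$ there
is a set $A\subset\TT_q$ with $|A|\ge\delta|\TT_q|$ such that $x+y\notin A$ whenever $x\in A$ and $y\in S_q$. Then there is
a measurable $E\subset\TT$ of measure at least $\delta$ with $\cQ(1_E)=0$.
\end{proposition}

\begin{remark}
The choice of scale by pigeonholing in the proof is that of Bourgain~\cite{Bou} and Magyar~\cite{Mag}, and the final
compactness step is as in~\cite{CS}. Fourier analysis on lattices has been applied to arbitrary colorings of the plane by
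Davies~\cite{Dav}. The recent proof that the plane is not five-colorable~\cite{OAI} also dispenses with any regularity of
the color classes. We claim no priority for the principle of passing from arbitrary colorings to measurable ones.
\end{remark}

\begin{proof}
Fix $0<\eta<1$ and take $Q,R$ from~\eqref{eq:magyar}. Enlarge $R$ so that $|\hat\sigma(k)|\le\eta$ for $|k|>R$. Put
$q_i=q_0Q^i$, with $q_0$ so large that for all $i\ge0$ the bound~\eqref{eq:magyar} holds at $q_i$, we have $q_iT>2R$, and
\begin{equation}\label{eq:close}
 |\hat\sigma_{q_i}(l)-\hat\sigma(l)|\le\eta,\qquad|e_l(x)-1|\le\eta\qquad\text{for }|l|\le R,\ x\in[0,1/q_i)^n.
\end{equation}
Let $J=\lceil1/\eta\rceil$ and $q=q_J$, and let $f$ be the indicator of the given set $A\subset\TT_q$. Its Fourier
coefficients are indexed by $k\in\ZZ^n/qT\ZZ^n$ and satisfy $\sum_k|\hat f(k)|^2\le1$.

The sets $W_i=\{k:\dist(k,q_iT\ZZ^n)\le R\}$, $0\le i\le J$, are well defined modulo $qT$ and decrease with $i$. Hence
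there is $1\le i\le J$ such that the sum of $|\hat f(k)|^2$ over $W_{i-1}\setminus W_i$ is at most $\eta$. Since
$S_{q_i}\subset S_q$, the hypothesis on $A$ gives $\sum_k|\hat f(k)|^2\hat\sigma_{q_i}(k)=0$. Outside $W_{i-1}$ we have
$|\hat\sigma_{q_i}|\le\eta$ by~\eqref{eq:magyar}. Therefore
\begin{equation}\label{eq:major}
 \sum_{k\in W_i}|\hat f(k)|^2\hat\sigma_{q_i}(k)\le2\eta\,.
\end{equation}

For $x\in\TT_q$ define $f_x$ on $\TT_{q_i}$ by $f_x(z)=f(x+z)$. Its coefficient $\hat f_x(l)$ is the sum of
$\hat f(k)e_k(x)$ over $k\equiv l$ modulo $q_iT$. Thus, for uniform $x$, the expectation $\EE|\hat f_x(l)|^2$ is the sum of
$|\hat f(k)|^2$ over the same $k$. The function $\hat\sigma_{q_i}$ has period $q_iT$, and the vectors with $|l|\le R$ are
distinct modulo $q_iT$. So~\eqref{eq:major} says that
\begin{equation}\label{eq:major2}
 \EE\sum_{|l|\le R}|\hat f_x(l)|^2\hat\sigma_{q_i}(l)\le2\eta\,.
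\end{equation}

Let $g_x:\TT\to\{0,1\}$ be equal to $f_x(z)$ on each cube $z+[0,1/q_i)^n$. Then $\hat g_x(l)=\hat f_x(l)\zeta_l$, where
$\zeta_l$ is the mean of $e_{-l}$ over $[0,1/q_i)^n$. By~\eqref{eq:close}, $1-2\eta\le|\zeta_l|^2\le1$ for $|l|\le R$.
In~\eqref{eq:major2}, replacing $\hat\sigma_{q_i}$ by $\hat\sigma$ costs at most $\eta$, replacing $f_x$ by $g_x$ costs at
most $2\eta$, and adding the terms with $|l|>R$ costs at most $\eta$. Hence
$$ \EE\,\cQ(g_x)\le6\eta,\qquad\EE\int g_x\ge\delta\,. $$
Choose $x$ with $\int g_x-\eta^{-1/2}\cQ(g_x)\ge\delta-6\sqrt\eta$. As $\cQ\ge0$ and $\int g_x\le1$, this function has
integral at least $\delta-6\sqrt\eta$ and $\cQ(g_x)\le7\sqrt\eta$.

Let $\eta\to0$ and take a weak limit $g:\TT\to[0,1]$ in $L^2$ along a subsequence. All Fourier coefficients converge and
$\hat\sigma(k)\to0$ as $|k|\to\infty$, so~\eqref{eq:Q} gives $\cQ(g)=0$, while $\int g\ge\delta$. The set $E=\{g>0\}$ has
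the required properties.
\qed
\end{proof}

\begin{proof}[Lemma~\ref{lem:flat}]
(a) Put $f=1_A$, $t_0=\cos\varphi$ and
$$ u=\sum_kG_k(t_0)f_k,\qquad v=\sum_kG_k'(t_0)f_k\,. $$
By~\eqref{eq:decay}, $u\in H^h$ and $v\in H^{h-1}$. Let $B$ be a measurable subset of $A$. The function
$t\mapsto\langle1_B,R_tf\rangle$ is nonnegative and vanishes at $t_0$, and by~\eqref{eq:decay} it is continuously
differentiable. So its derivative vanishes at $t_0$ as well, that is, $\langle1_B,u\rangle=\langle1_B,v\rangle=0$. Since
$B$ is arbitrary, $u=v=0$ a.e.\ on $A$.

By~\eqref{eq:local}, $\langle f,\Delta^iu\rangle=0$ for $2i\le h$ and $\langle f,\Delta^iv\rangle=0$ for $2i\le h-1$. In
terms of $c_k=\|f_k\|^2$,
\begin{equation}\label{eq:moments}
 \sum_kc_k\lambda_k^iG_k(t_0)=0\quad(2i\le h),\qquad\sum_kc_k\lambda_k^iG_k'(t_0)=0\quad(2i\le h-1)\,.
\end{equation}
Now write the $j$-th derivative of $G_k$ as $P_j(\lambda_k,t)G_k+Q_j(\lambda_k,t)G_k'$. By~\eqref{eq:ode} we may take
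$P_0=1$, $Q_0=0$ and
$$ P_{j+1}=\partial_tP_j-\frac{\lambda Q_j}{1-t^2}\,,\qquad Q_{j+1}=P_j+\partial_tQ_j+\frac{(n-1)tQ_j}{1-t^2}\,. $$
By induction, $P_j$ and $Q_j$ are polynomials in $\lambda$ of degrees at most $j/2$ and $(j-1)/2$. So for $j\le h$ the
number $K_A^{(j)}(t_0)$ is a linear combination of the sums in~\eqref{eq:moments}, and it vanishes.

(b) Let $u(x)=\int1_E(x+y)\,d\sigma(y)$. Then $u\ge0$ and $\int_Eu=\cQ(1_E)=0$, so $u=0$ a.e.\ on $E$. Also
$\hat u(k)=\hat1_E(k)\Omega_n(r_k)$, so $u\in H^{(n-1)/2}$. By~\eqref{eq:local}, $\langle1_E,(-\Delta)^iu\rangle=0$ for
$2i\le(n-1)/2$. This is~\eqref{eq:flatE} for $P(r)=r^{2i}$.
\qed
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

It may help to say first what flatness is used for. A set of diameter $\varphi$ has measure at most $\omega_n(\varphi/2)$, by
the isodiametric inequality. Its kernel vanishes at every angle beyond $\varphi$. A flat kernel vanishes only at
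$\varphi$, but to high order, and this turns out to imply the same bound up to a constant: on average, the part of $A$
within angle $\varphi$ of a point of $A$ has measure $O(\omega_n(\varphi/2))$. When $\varphi=\pi/2$, applying this
around $x$ and around $-x$ covers the whole sphere.

\begin{proof}[Theorem~\ref{th:sphere}]
Let $n\ge4$ be even, and let $A$ avoid the angle $\varphi$ and have measure $\mu>0$. By Lemma~\ref{lem:flat}, $K_A(t)$ is
flat at $\cos\varphi$. Hence $K_A(-t)=\sum_k(-1)^kc_kG_k(t)$ is flat at $\cos(\pi-\varphi)$. Apply Lemma~\ref{lem:iso} below
to both series and add the results. Since $\varpi$ is symmetric, the two integrals add up to $\int K_A\,d\varpi=\mu^2$.
Also $\sum_{k\ge1}c_k\le\mu$. Thus
$$ \mu^2\le\gamma_n\left(\frac{\sin^{n-1}(\varphi/2)}{\cos(\varphi/2)}+\frac{\cos^{n-1}(\varphi/2)}{\sin(\varphi/2)}\right)\mu\,, $$
which is~\eqref{eq:sphere}.

We have $\gamma_n=(2+o(1))/\sqrt{\pi n}$. By~\eqref{eq:cap}, the first term of the bound is
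$(2\sqrt2+o(1))\,\omega_n(\varphi/2)$. The second term equals the first if $\varphi=\pi/2$, and is exponentially smaller if
$\varphi>\pi/2$. This proves the upper bounds in~\eqref{eq:dcap} and~\eqref{eq:obtuse} for even $n$, with constant
$2\sqrt2$. For odd $n$ use~\eqref{eq:mono}, which loses a factor $(1+o(1))/\sin(\varphi/2)\le\sqrt2+o(1)$. The lower bounds
are the examples from the introduction.
\qed
\end{proof}

\begin{lemma}\label{lem:iso}
Let $n\ge4$ be even and $0<\psi<\pi/2$. Let $K=\sum_kc_kG_k$ with real coefficients, $\sum_k|c_k|<\infty$ and $c_0\ge0$. If
$K$ is flat at $\cos2\psi$, then
\begin{equation}\label{eq:iso}
 \int_{\cos2\psi}^1K\,d\varpi\le\gamma_n\frac{\sin^{n-1}\psi}{\cos\psi}\sum_{k\ge1}|c_k|\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $I(s)=\int_{1-2s}^1K\,d\varpi=\sum_kc_kI_k(s)$ and $s_0=\sin^2\psi$. By~\eqref{eq:decay} this series may be
differentiated termwise $h+1$ times on $(0,1)$. By flatness, the derivatives of $I$ of orders $1,\ldots,h+1$ vanish at
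$s_0$. The number $(DI)'(\psi)$ depends only on the derivatives of $I$ at $s_0$ of orders $0,\ldots,h+1$. So we may compute
it after replacing $I$ by the constant $I(s_0)$. For the constant function $1$ we have
$$ (D1)(\psi)=\frac{\Gamma(n-3/2)}{\Gamma(a)}\sin^{2-n}\psi\,. $$
Comparing with Proposition~\ref{pr:double} gives the identity
\begin{equation}\label{eq:identity}
 I(s_0)\,(n-2)\frac{\Gamma(n-3/2)}{\Gamma(a)}\,\frac{\cos\psi}{\sin^{n-1}\psi}=-\sum_{k\ge0}c_kb_kU_k'(\psi)\,.
\end{equation}
The term $k=0$ on the right is nonpositive, because $c_0\ge0$ and $U_0$ is increasing. We claim that for $k\ge1$
\begin{equation}\label{eq:sonin}
 b_k|U_k'(\psi)|\le b_k|U_k'(\pi/2)|=\frac{2\,\Gamma(n-1)}{\sqrt\pi\,\Gamma(a)}\,.
\end{equation}
Together with~\eqref{eq:identity} this proves~\eqref{eq:iso}.

For the equality in~\eqref{eq:sonin}, use~\eqref{eq:U1} and the Chu--Vandermonde identity:
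$$ |U_k'(\pi/2)|=\big|\hyp(1-k,k+n-1;n-\tfrac12;1)\big|=\frac{(3/2)_{k-1}}{(n-1/2)_{k-1}}
 =\frac{\Gamma(k+1/2)\,\Gamma(n-1/2)}{\Gamma(3/2)\,\Gamma(k+n-3/2)}\,. $$
On multiplying by~\eqref{eq:bk}, the dependence on $k$ cancels.

The inequality follows from Sonin's classical argument, cf.~\cite[\S7.31]{Sze}. By~\eqref{eq:U2}
and~\cite[(4.7.11)]{Sze}, the function $U=U_k$ satisfies
$$ U''+wU=0,\qquad w(\psi)=(2k+n-2)^2-\frac{(n-1)(n-2)}{\sin^2\psi}\,. $$
On $(0,\pi/2]$ the function $w$ increases from $-\infty$ to a positive value. Let $\psi_1$ be its zero. The quantity
$U'^2+wU^2$ has derivative $w'U^2\ge0$, and $U(\pi/2)=0$. So on $[\psi_1,\pi/2]$,
$$ U'^2\le U'^2+wU^2\le U'(\pi/2)^2\,. $$
Near zero both $U$ and $U'$ are positive, and on $(0,\psi_1)$ the functions $U''$ and $U$ have the same sign. Hence $U'$ is
positive and increasing on $(0,\psi_1]$, and there it is at most $U'(\psi_1)\le|U'(\pi/2)|$.
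\qed
\end{proof}

\medskip

\begin{proof}[Theorems~\ref{th:euclid} and~\ref{th:chi}]
For $n\le4$ both statements follow from the trivial bounds $m_1(\RR^n)\le1/2$ and $\chi(\QQ^n)\ge2$.

Let $n\ge5$ be odd and $L=n-2$. Let $E\subset\TT$ have measure $\mu>0$ and $\cQ(1_E)=0$. Take $\Lambda=\Omega_nP$ from
Lemma~\ref{lem:cert} below. By~\eqref{eq:flatE},
$$ 0=\sum_k|\hat1_E(k)|^2\Lambda(r_k)\ge\mu^2\Lambda(0)-\frac2{\sqrt3}\,\mu\,. $$
Denote the value $\Lambda(0)$ in~\eqref{eq:cert} by $N_L$. We have $N_3=5$ and $N_{L+2}/N_L=4+\frac3{L(L+2)}>4$, so
$N_L\ge\frac58\,2^L$. Therefore
\begin{equation}\label{eq:odd}
 \mu\le\frac{2}{\sqrt3\,N_{n-2}}\le\frac{64}{5\sqrt3}\,2^{-n}<7.5\cdot2^{-n}\,.
\end{equation}

Now let $n\ge5$ be arbitrary, and let $A\subset\RR^n$ be measurable and avoid distance one. The set
$(A\cap[-T,T]^n)+(2T+2)\ZZ^n$ also avoids distance one, and it is periodic. For odd $n$ its density is bounded
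by~\eqref{eq:odd}. For even $n$, apply~\eqref{eq:odd} in dimension $n-1$ to its sections by the hyperplanes
$x_n=\mathrm{const}$, which gives $15\cdot2^{-n}$. Letting $T\to\infty$ proves Theorem~\ref{th:euclid}.

Next let $n\ge5$ be odd, and suppose that $\QQ^n$ is properly colored with $M$ colors. Fix an integer $T\ge3$. For each
$q$, take the largest color class in $[0,T-2)^n\cap q^{-1}\ZZ^n$ and view it as a subset $A$ of $\TT_q$. If $x,x'\in A$ and
$x+y\equiv x'$ modulo $T$ for some $y\in S_q$, then every coordinate of $x+y-x'$ is less than $T$ in absolute value. So
$x+y=x'$, which the coloring forbids. Thus Proposition~\ref{pr:rational} applies with $\delta=(1-2/T)^n/M$,
and~\eqref{eq:odd} bounds $\delta$. Letting $T\to\infty$ gives
\begin{equation}\label{eq:chiodd}
 \chi(\QQ^n)\ge\frac{\sqrt3}2\,N_{n-2}\ge\frac{2^n}{7.5}\,.
\end{equation}
For even $n$ use $\chi(\QQ^n)\ge\chi(\QQ^{n-1})$.
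\qed
\end{proof}

\begin{lemma}\label{lem:cert}
Let $n\ge5$ be odd and $L=n-2$. There is an even polynomial $P$ of degree at most $(n-1)/2$ such that $\Lambda=\Omega_nP$
satisfies
\begin{equation}\label{eq:cert}
 \Lambda(0)=\frac{L\,(2L-1)!!}{(L!!)^2}\,,\qquad\Lambda(r)\ge-\frac2{\sqrt3}\quad\text{for all }r>0\,.
\end{equation}
\end{lemma}

\begin{proof}
We use the Riccati--Bessel functions
$$ u_j(r)=\sqrt{\pi r/2}\,J_{j+1/2}(r),\qquad v_j(r)=\sqrt{\pi r/2}\,Y_{j+1/2}(r)\,, $$
whose properties can be found in~\cite[Chapter 10]{DLMF}. Both solve $y''+(1-j(j+1)/r^2)y=0$, and both satisfy
\begin{equation}\label{eq:rec}
 y_j'=y_{j-1}-\frac jr\,y_j=\frac{j+1}r\,y_j-y_{j+1}\,.
\end{equation}
They have no zeros in $(0,j+1/2]$, where $u_j>0>v_j$, see~\cite[(10.21.3)]{DLMF}. By~\cite[\S10.49(iv)]{DLMF}, the squared
modulus $M_j^2=u_j^2+v_j^2$ is
$$ M_j^2(r)=\sum_{i=0}^j\binom{2i}i4^{-i}\,\frac{(j+i)!}{(j-i)!}\,r^{-2i}\,. $$
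So $M_j$ is nonincreasing and $r^jM_j$ is nondecreasing. Since $(j+i)!/(j-i)!\le(j+1/2)^{2i}$, we also get
\begin{equation}\label{eq:modulus}
 M_j^2(r)\le\big(1-(j+\tfrac12)^2/r^2\big)^{-1/2}\qquad(r>j+\tfrac12)\,.
\end{equation}

Put $\ell=(n-3)/2$, so that $L=2\ell+1$ and $\Omega_n(r)=L!!\,u_\ell(r)/r^{\ell+1}$. Define
$$ X=u_\ell v_L'-v_\ell u_L',\qquad\Lambda=u_\ell X,\qquad P(r)=r^{\ell+1}X(r)/L!!\,. $$
The cross products $C_j=u_\ell v_j-v_\ell u_j$ are, up to sign, Lommel polynomials in $1/r$. They satisfy $C_\ell=0$,
$C_{\ell+1}=-1$ and $C_{j+1}=\frac{2j+1}rC_j-C_{j-1}$. So for $j>\ell$ the polynomial $C_j$ has the degree and parity of
$j-\ell-1$, and its leading coefficient is $-(2j-1)!!/(2\ell+1)!!$. By~\eqref{eq:rec}, $X=C_{L-1}-\frac LrC_L$. This has the
degree and parity of $\ell+1$, and leading coefficient $L(2L-1)!!/L!!$. Hence $P$ is an even polynomial of degree at most
$\ell+1=(n-1)/2$, and $\Lambda(0)=P(0)$ has the stated value.

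It remains to bound $\Lambda$ from below. Let $\rho=\sqrt{L(L+1)}$ and $w(r)=1-\rho^2/r^2$. Let $y=\alpha u_L+\beta v_L$ with
$\alpha^2+\beta^2=1$. The quantity $y'^2+wy^2$ has derivative $w'y^2\ge0$ and tends to $1$ at infinity. Therefore
\begin{equation}\label{eq:energy}
 |y'(r)|\le1\qquad(r\ge\rho)\,.
\end{equation}
For $r\ge\rho$ this gives $|X|\le M_\ell$. Since $\ell+1/2=L/2$, the bound~\eqref{eq:modulus} yields
$|\Lambda|\le M_\ell^2\le2/\sqrt3$.

Now let $r\le\rho$. Here $u_L>0>v_L$ and $u_L''=-wu_L\ge0$. As $u_L'(0)=0$, \eqref{eq:energy} gives $0<u_L'\le1$. Since
$M_L$ is nonincreasing, $v_Lv_L'\le-u_Lu_L'<0$, so $v_L'>0$. Hence
$$ \Lambda=u_\ell^2v_L'-u_\ell v_\ell u_L'\ge-\tfrac12M_\ell^2\,u_L'\,. $$
Put $r_1=3L/5$. For $r\ge r_1$ the bound~\eqref{eq:modulus} gives $M_\ell^2\le6/\sqrt{11}<2$, so $\Lambda\ge-1$ on
$[r_1,\rho]$. For $r\le r_1$, the monotonicity of $r^\ell M_\ell$ gives $M_\ell^2(r)\le2(r_1/r)^{L-1}$. Moreover,
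by~\eqref{eq:rec}, the positivity of $u_{L+1}$ and the bound $|\Omega_{2L+3}|\le1$,
$$ u_L'(r)\le\frac{L+1}r\,u_L(r)\le\frac{(L+1)\,r^L}{(2L+1)!!}\le\frac{r^L}{(2L-1)!!}\,. $$
By concavity of the logarithm, $\log(2L-1)!!\ge\frac12\int_0^{2L}\log x\,dx$, that is, $(2L-1)!!\ge(2L/e)^L$. Thus for
$r\le r_1$,
$$ \tfrac12M_\ell^2\,u_L'\le\frac{r_1^L}{(2L-1)!!}\le\left(\frac{3e}{10}\right)^L<1\,, $$
and again $\Lambda\ge-1$.
\qed
\end{proof}

\smallskip

\begin{proof}[Corollary~\ref{cor:borsuk}]
We use the map of Kahn and Kalai~\cite{KK}. The matrices $xx^T$, $x\in\Sph^{n-1}$, lie in an affine space of dimension
$n(n+1)/2-1$, and $\|xx^T-yy^T\|^2=2-2\langle x,y\rangle^2$. So the diameter of this set is attained exactly at orthogonal
pairs. Given a partition into parts of smaller diameter, take the closures of the parts and then their preimages. These are
closed sets that cover $\Sph^{n-1}$ and contain no orthogonal pairs. Hence $b(d)\ge1/m(n,\pi/2)$ whenever
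$n(n+1)/2-1\le d$. The largest such $n$ is at least $\sqrt{2d}-2$, and~\eqref{eq:dcap} together with~\eqref{eq:cap}
completes the proof.
\qed
\end{proof}

\section{Discussion and open problems}\label{sec:disc}

\subsection{Evaluation}

The bounds are explicit and are already informative in moderate dimensions.
\begin{itemize}
\item For even $n$, \eqref{eq:sphere} reads $m(n,\pi/2)\le\gamma_n2^{2-n/2}$. This gives $m(10,\pi/2)\le0.051$ and
$m(24,\pi/2)\le2.4\cdot10^{-4}$. For $n\le8$ the numerical bounds of~\cite{DOV} remain better.
\item From~\eqref{eq:chiodd} we get $\chi(\QQ^9)\ge75$, $\chi(\QQ^{11})\ge301$ and $\chi(\QQ^{23})>1.26\cdot10^6$. The same
bounds hold for $\RR^n$.
\end{itemize}

\subsection{Linear programming bound}

Theorem~\ref{th:sphere} uses nothing about $A$ beyond~\eqref{eq:kernel} and flatness. So for even $n$ and fixed
$\varphi\ge\pi/2$, the program~\eqref{eq:theta} with the constraints $K^{(j)}(\cos\varphi)=0$, $j\le n/2-1$, is within a
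factor $2\sqrt2+o(1)$ of the truth. The inequality $K\ge0$ enters only through the proof of Lemma~\ref{lem:flat}.

The constant is lost in~\eqref{eq:sonin}, where we bound each oscillating term of~\eqref{eq:identity} by its maximum. We do
not know how to recover this loss, and the exact double cap conjecture remains open. It would be natural to add the
flatness constraints to the hierarchies of~\cite{DOV,Bek}.

\subsection{On Euclidean space and acute angles}

Unlike Theorem~\ref{th:sphere}, Theorems~\ref{th:euclid} and~\ref{th:chi} are not matched by known constructions. The
following questions remain.
\begin{itemize}
\item Is $m_1(\RR^n)<2^{-n}$ for large $n$, and is it exponentially smaller? For unions of balls of diameter one there is an
exponential gain, because the centers form a sphere packing. Our certificate does not detect this.
\item What is the exponential growth rate of $\chi(\RR^n)$? Theorem~\ref{th:chi} and~\cite{LR} place the base between $2$
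and $3$.
\item What is the order of $m(n,\varphi)$ for $\varphi<\pi/2$? Lemma~\ref{lem:iso} holds for all angles, but for acute
angles the bound~\eqref{eq:sphere} is dominated by the cap of radius $(\pi-\varphi)/2$.
\item Proposition~\ref{pr:rational} gives no useful control of the denominators. How small can a finite unit distance
graph in $\RR^n$ with chromatic number $2^{n-o(n)}$ be?
\end{itemize}

\end{document}
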